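\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\mm}{\mathfrak{m}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Knapp's Example as an Obstruction in Calder\'on's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Electrical measurements are often available only on a part of the boundary. In $\R^d$, for $d\ge3$, we construct different continuous scalar conductivities that give the same measurements on any prescribed non-dense part of the boundary, and that belong to $W^{s,p}$ whenever $s<\min\{1,\frac12+\frac{d-2}{2p}\}$. The cause is a failure of unique continuation, and for this property the exponent is sharp. If $d+2\le p<\infty$, unique continuation holds for all conductivities in $W^{s,p}$ if and only if $s\ge\frac12+\frac{d-2}{2p}$. In the scale-invariant spaces $W^{s,d/s}$ it holds if and only if $s\ge\frac{d}{d+2}$. The new ingredient is a way to assemble copies of Knapp's example into an exact solution.
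\end{abstract}

\section{Introduction}

In electrical imaging one applies voltages to the surface of a body and records the currents they produce. Calder\'on \cite{Cal} asked whether these data determine the conductivity inside. Much of the later work has tried to find out how rough the conductivity may be.

Throughout, $d\ge3$, and a \emph{conductivity} is a real scalar function $\gamma$ bounded above and below by positive constants. In a bounded Lipschitz domain $\Omega\subset\R^d$, the potential with boundary value $f$ solves
\[
L_\gamma u:=\dv(\gamma\nabla u)=0,\qquad u|_{\partial\Omega}=f.
\]
The Dirichlet-to-Neumann map is the symmetric operator with quadratic form
\[
\langle\Lambda_\gamma f,f\rangle=\min\Big\{\int_\Omega\gamma|\nabla\psi|^2\;\Big|\;\psi\in H^1(\Omega),\ \psi|_{\partial\Omega}=f\Big\}.
\]
If only an open set $\Gamma\subset\partial\Omega$ is accessible, we know the restriction $\Lambda^\Gamma_\gamma$ of this form to functions supported in $\Gamma$. We call it the local data.

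For data on the whole boundary, Sylvester and Uhlmann \cite{SU} proved uniqueness for smooth conductivities. Haberman and Tataru \cite{HT} and Caro and Rogers \cite{CR} reached the Lipschitz class. The theory of unique continuation suggested that the limit should be the scale-invariant space $W^{1,d}$. Haberman \cite{Hab} reached it for $d=3,4$. In higher dimensions, Ham, Kwon and Lee \cite{HKL} and Ponce-Vanegas \cite{PV} approached it with bilinear restriction estimates, and the latter obtained $W^{s,p}$ for $s>1+\frac{d-5}{2p}$ and $p\ge d$, when $d=5,6$.

The picture has changed recently. Chen, Jiang, Liu and Tao proved uniqueness in $W^{1,d}$, then in $W^{1,2}$, and in $W^{s,p}$ for $s-\frac dp>\sqrt3-1$ \cite{CJLT1,CJLT2}; see also Liu \cite{Liu}. On the other side, uniqueness fails for bounded measurable conductivities \cite{OA1}, in $W^{s,p}$ for $sp<\frac12$ \cite{CJLT2}, and in $W^{1,p}$ for $p<2$ \cite{Below}. All these classes are far below the critical line $sp=d$. With local data, smooth Riemannian metrics are determined up to diffeomorphism \cite{OA2}, while Daud\'e, Kamran and Nicoleau \cite{DKN} found counterexamples among anisotropic H\"older conductivities.

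We show that, for scalar conductivities and local data, uniqueness fails even on the subcritical side $sp>d$, and with more than half a derivative. The relevant exponent is
\[
s_d(p):=\frac12+\frac{d-2}{2p}.
\]

\begin{theorem}[Nonuniqueness]\label{thm:nonunique}
Let $\Omega\subset\R^d$ be a bounded Lipschitz domain, and let $\Gamma\subset\partial\Omega$ be open with $\overline\Gamma\ne\partial\Omega$. There are conductivities $\gamma_1\ne\gamma_2$, continuous in $\overline\Omega$ and equal near $\overline\Gamma$, such that $\Lambda^\Gamma_{\gamma_1}=\Lambda^\Gamma_{\gamma_2}$ and
\[
\gamma_1,\gamma_2\in W^{s,p}(\Omega)\quad\text{for all }1\le p\le\infty\text{ and }0<s<\min\{1,s_d(p)\}.
\]
\end{theorem}

We say that $\gamma$ has the \emph{unique continuation property} in a connected open set $D$ if every $H^1_{\rm loc}(D)$ solution of $L_\gamma u=0$ that vanishes in an open subset vanishes in $D$. Wolff's theorem \cite{W1} gives this property for $\gamma\in W^{1,d}$, and Liu \cite{Liu} proved it for $\gamma\in C^{1/2}$; see Jeznach \cite{Jez} for the history of the scalar question. The classical counterexamples of Pli\'s \cite{Plis} and Miller \cite{Mil} are anisotropic. The next two theorems locate the threshold in the Sobolev scale.

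\begin{theorem}[Unique Continuation]\label{thm:UC}
Let $1\le p<\infty$ and $s\ge\max\{s_d(p),d/p\}$. Every conductivity in $W^{s,p}_{\rm loc}(D)$ has the unique continuation property in $D$.
\end{theorem}

\begin{theorem}[Counterexample]\label{thm:counter}
There are a continuous function $\frac12\le\gamma\le2$ in $\R^d$ and a solution $u\in C^1(\R^d)$ of $L_\gamma u=0$ such that
\[
\{x_1=0\}\subset\supp u\subset\{x_1\le0\},
\]
and $\gamma\in W^{s,p}_{\rm loc}(\R^d)$ for all $1\le p\le\infty$ and $0<s<\min\{1,s_d(p)\}$.
\end{theorem}

The curves $s=s_d(p)$ and $s=d/p$ cross at $p=d+2$. We therefore get two exact statements, both including the endpoint:
\begin{itemize}
\item For $d+2\le p<\infty$, all conductivities in $W^{s,p}$ have the unique continuation property if and only if $s\ge s_d(p)$.
\item All conductivities in the scale-invariant space $W^{s,d/s}$ have it if and only if $s\ge\frac d{d+2}$.
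\end{itemize}
Thus the critical line does not end at $W^{1,d}$, but it does not go all the way down to $s=\frac12$ either.

The method of Sylvester and Uhlmann has two steps. It first recovers the potential $q=\gamma^{-1/2}\Delta\gamma^{1/2}$, and then it recovers $\gamma$ from $q$. For rough conductivities we say that $\gamma_1$ and $\gamma_2$ \emph{have the same potential} if $w=(\gamma_2/\gamma_1)^{1/2}$ lies in $H^1(\Omega)$ and $L_{\gamma_1}w=0$; in the smooth case this means $q_1=q_2$. With full data the second step is automatic. With local data it has a sharp threshold.

\begin{theorem}\label{thm:second}
Let $\Omega$ and $\Gamma\neq\emptyset$ be as in Theorem~\ref{thm:nonunique}, with $\Omega$ connected, and let $d+2\le p<\infty$ and $s>0$. Consider pairs of conductivities in $W^{s,p}(\Omega)$ with the same potential and with $w=1$ on $\Gamma$. The implication
\[
\Lambda^\Gamma_{\gamma_1}=\Lambda^\Gamma_{\gamma_2}\quad\Longrightarrow\quad\gamma_1=\gamma_2
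\]
holds for all such pairs if and only if $s\ge s_d(p)$.
\end{theorem}

Two questions remain open. We do not prove the first step, so we do not obtain uniqueness from local data for arbitrary pairs above the threshold. And for $p<d+2$ our theorems leave a gap below the line $s=d/p$.

\subsection{Restriction Theory}

The characteristic set of the conjugated Laplacian is a $(d-2)$-sphere, and this is how restriction theory enters \cite{Hab,HKL,PV}. We need only its most classical result.

\begin{theorem}[Tomas--Stein \cite{Tom}]\label{thm:TS}
If $n\ge2$, then $\norm{\widehat h}_{L^2(S^{n-1})}\lesssim\norm h_{L^{2(n+1)/(n+3)}(\R^n)}$.
\end{theorem}

We combine it with a lemma of Wolff, of which we state the special case we use.

\begin{theorem}[Wolff {\cite[Lemma 1]{W1}}]\label{thm:Wolff}
Let $\mu\neq0$ be a finite, positive, absolutely continuous measure with compact support in $\R^d$, and let $\mathcal B$ be a closed ball. There are points $k_j\in\mathcal B$ and pairwise disjoint convex bodies $E_j$ such that
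\[
\int_{E_j}e^{k_j\cdot x}\,d\mu\ge\frac12\int e^{k_j\cdot x}\,d\mu\qquad\text{and}\qquad\sum_j|E_j|^{-1}\ge c_d|\mathcal B|.
\]
\end{theorem}

The following heuristic count explains the exponent. At frequency $\tau$, a convex Carleman weight absorbs oscillations of $\gamma$ of size less than $\tau^{-1/2}$. An oscillation of that size can hold a wave in a Knapp plate $E$ of dimensions $\tau^{-1/2}\times\tau^{-1/2}\times\tau^{-3/4}\times\dots\times\tau^{-3/4}$. By Theorem~\ref{thm:Wolff}, one needs $\tau^d|E|$ disjoint plates to defeat all the weights. They fill a volume $\tau^d|E|^2=\tau^{-(d-2)/2}$, so the oscillation has $L^p$ norm $\tau^{-s_d(p)}$.

Knapp's example usually shows only that an estimate cannot be improved. The point of Theorem~\ref{thm:counter} is that here the plates can be joined into a true solution, with a real and scalar coefficient.

The notation is collected at the end of the paper.

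\section{Outline of the Proof}

We prove Theorem~\ref{thm:UC} in Section~\ref{sec:UC}. In Section~\ref{sec:correction} we show that a non-degenerate, almost harmonic function can be corrected to an exact solution of a scalar conductivity equation. In Section~\ref{sec:counter} we build such a function and prove Theorem~\ref{thm:counter}.

Here we deduce the statements on Calder\'on's problem. The passage from a failure of unique continuation to a pair with equal data is due to Daud\'e, Kamran and Nicoleau \cite{DKN}.

\begin{lemma}\label{lem:gauge}
Suppose that $\gamma_1$ and $\gamma_2=w^2\gamma_1$ have the same potential and that $w=1$ on $\Gamma$. For every real Lipschitz function $f$ with compact support in $\Gamma$,
\[
\langle(\Lambda_{\gamma_1}-\Lambda_{\gamma_2})f,f\rangle=\langle\Lambda_{\gamma_1}w,f^2\rangle.
\]
\end{lemma}
\begin{proof}
The map $\psi\mapsto w\psi$ is a bijection of the set of functions in $H^1\cap L^\infty$ with trace $f$. By the maximum principle, this set contains the minimizers for both conductivities. Multiply the identity $|\nabla(w\psi)|^2=w^2|\nabla\psi|^2+\nabla w\cdot\nabla(w\psi^2)$ by $\gamma_1$ and integrate. The last term gives $\langle\Lambda_{\gamma_1}w,f^2\rangle$ for every $\psi$, and we minimize over $\psi$.
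\end{proof}

We also use conformal invariance. If $\Phi$ is a M\"obius map and $L_\gamma u=0$, then $u\circ\Phi$ solves the equation with conductivity $|\Phi'|^{d-2}\gamma\circ\Phi$. Away from the pole, this operation preserves $W^{s,p}_{\rm loc}$.

\begin{proof}[Proof of Theorem~\ref{thm:nonunique}]
Take a small ball $B$ centered in $\partial\Omega$, with $\overline B\cap\overline\Gamma=\emptyset$. Its boundary contains points of $\Omega$, and also a point $a\notin\overline\Omega$. Let $\Phi$ be a M\"obius map from $B$ onto $\{x_1<0\}$ that sends $a$ to infinity. With $\gamma$ and $u$ from Theorem~\ref{thm:counter}, and $\lambda>0$ small, put
\[
\gamma_1=|\Phi'|^{d-2}\gamma\circ\Phi,\qquad w=1+\lambda\,u\circ\Phi,\qquad\gamma_2=w^2\gamma_1.
\]
The function $w\in C^1(\overline\Omega)$ is positive, solves $L_{\gamma_1}w=0$, and equals one outside $B$. It is not identically one in $\Omega$. Both conductivities have the stated regularity. Since $\nabla w=0$ near $\overline\Gamma$, the right side in Lemma~\ref{lem:gauge} vanishes, and by density $\Lambda^\Gamma_{\gamma_1}=\Lambda^\Gamma_{\gamma_2}$.
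\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
For $s<s_d(p)$, the pair just constructed violates the implication. For the converse we may assume $s=s_d(p)<1$. Polarizing Lemma~\ref{lem:gauge}, we see that the current $\Lambda_{\gamma_1}w$ vanishes on $\Gamma$. Let $B$ be a small ball centered in $\Gamma$. Extend $\gamma_1$ to a conductivity in $W^{s,p}(\R^d)$ locally, by Sobolev extension and truncation, and extend $w-1$ by zero to $\Omega\cup B$. The extension is a solution, so $w=1$ by Theorem~\ref{thm:UC}.
\end{proof}

\section{Unique Continuation}\label{sec:UC}

We follow Wolff's scheme \cite{W1}, with a convex term in the weight as in Koch and Tataru \cite{KT}. Wolff needs a perturbation in $L^d$. We can work with $L^{d+2}$ because, after mollifying $\gamma$ at the wavelength, only one frequency scale matters. Mollification at this scale is also used in \cite{CJLT2,Liu}. In this section
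\[
r:=\frac{2(d+2)}{d+4},\qquad r'=\frac{2(d+2)}d,\qquad\frac1r-\frac1{r'}=\frac2{d+2}.
\]

\subsection{A Carleman Estimate at Frequency One}

For $\frac12\le|k|\le2$, the symbol of $e^{k\cdot x}\Delta e^{-k\cdot x}$ is $p_k(\xi)=|k|^2-|\xi|^2-2ik\cdot\xi$. It vanishes on the sphere $\Sigma_k=\{|\xi|=|k|,\ k\cdot\xi=0\}$. We have $|p_k|\sim\dist(\xi,\Sigma_k)$ when this distance is at most $\frac18$, and $|p_k|\sim1+|\xi|^2$ otherwise. As in \cite{HT}, we put $\norm h_{\dot X_k^b}=\norm{|p_k|^b\widehat h}_2$. Estimates of the following kind appear in \cite{KRS,HT,Hab,HKL,PV,JKL}; we include a proof of the form we need.

\begin{lemma}\label{lem:X}
If $Q$ is a cube of side $L\ge1$, then
\[
\norm h_{\dot X_k^{-1/2}}\lesssim\norm h_r\qquad\text{and}\qquad\norm{1_Qh}_{\dot X_k^{-1/2}}\lesssim L^{1/2}\norm h_{L^2(Q)}.
\]
\end{lemma}
\begin{proof}
Frequencies far from $\Sigma_k$ are harmless, since $L^r$ and $L^2$ embed in $H^{-1}$. For dyadic $\mu\le\frac18$, let $P_\mu$ be the projection to $\{\mu/2<\dist(\xi,\Sigma_k)\le\mu\}$. We must bound $\sum_\mu\mu^{-1}\norm{P_\mu h}_2^2$.

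Assume that $k$ is parallel to $e_1$. Let $\mathcal F_1$ be the Fourier transform in $x_1$, and let $r_0=\frac{2d}{d+2}$. Theorem~\ref{thm:TS} in $\R^{d-1}$, integrated over the radii, gives the first inequality in
\[
\norm{P_\mu h}_2^2\lesssim\mu\int_{|\xi_1|\le\mu}\norm{\mathcal F_1h(\xi_1,\cdot)}_{r_0}^2\,d\xi_1\lesssim\mu^{1+\frac2d}\norm h_{r_0}^2.
\]
The second follows from the inequalities of H\"older, Minkowski and Hausdorff--Young. We also have $\norm{P_\mu h}_2\le\norm h_2$. Real interpolation of these two bounds, with parameters $(\frac d{d+2},2)$, yields
\[
\sum_\mu\mu^{-1}\norm{P_\mu h}_2^2\lesssim\norm h_{L^{r,2}}^2\lesssim\norm h_r^2;
\]
see \cite[Theorems 5.3.1 and 5.6.1]{BL}.

If $h$ is supported in $Q$, then $|\widehat h|^2\lesssim|\widehat h|^2*L^d(1+L|\cdot|)^{-d-1}$. For $\mu\le1/L$, the $\mu$-neighborhood of $\Sigma_k$ fills a fraction $\lesssim(\mu L)^2$ of any ball of radius $1/L$. Hence $\norm{P_\mu h}_2\lesssim\min\{1,\mu L\}\norm h_2$, and the sum is $\lesssim L\norm h_2^2$.
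\end{proof}

For $0<\theta\le\frac1{10}$, large $\tau$ and $|k-e_d|\le\theta$, we define
\[
\phi(x)=\phi_k(x):=k\cdot x+\theta|x|^2/\tau.
\]
Note that $\frac12\le|\nabla\phi|\le2$ in $B_{2\tau}$.

\begin{lemma}\label{lem:Carleman}
If $W\in C_c^\infty(B_\tau)$ and $|\Delta W|\le S_0+S_1$, with $S_0,S_1\ge0$, then
\[
\norm{e^\phi W}_{r'}+\tau^{-1/4}\norm{e^\phi W}_2\lesssim_\theta\norm{e^\phi S_1}_r+\tau^{1/4}\norm{e^\phi S_0}_2.
\]
\end{lemma}
\begin{proof}
Write $\Delta W=h_0+h_1$ with $|h_i|\le S_i$. Cover $B_\tau$ with a grid of cubes $Q$ of side $L=\tau^{1/2}$ and centers $x_Q$. The affine function $\ell_Q$ tangent to $\phi$ at $x_Q$ satisfies $\phi-\ell_Q=\theta|x-x_Q|^2/L^2$. In the spaces associated with $\nabla\ell_Q$, we have $\norm{e^{\ell_Q}W}_{\dot X^{1/2}}=\norm{e^{\ell_Q}\Delta W}_{\dot X^{-1/2}}$. Lemma~\ref{lem:X} and its dual give
\begin{multline*}
\norm{e^\phi W}_{L^{r'}(Q)}+L^{-1/2}\norm{e^\phi W}_{L^2(Q)}\\
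\lesssim\sum_{Q'}e^{-c\theta|x_Q-x_{Q'}|^2/L^2}\Big(\norm{e^\phi S_1}_{L^r(Q')}+L^{1/2}\norm{e^\phi S_0}_{L^2(Q')}\Big).
\end{multline*}
Take the $\ell^2$ norm in $Q$, and use Young's inequality and $r\le2\le r'$.
\end{proof}

\subsection{Reduction to Frequency One}

If $p<d+2$, Sobolev embedding places $\gamma$ in $W^{d/(d+2),\,d+2}_{\rm loc}$. We may therefore assume that $d+2\le p<\infty$ and $s=s_d(p)$.

Suppose that a solution $u\not\equiv0$ vanishes in an open set. Then some ball compactly contained in $D$ is disjoint from $\supp u$ and touches it. After an inversion in this ball and a similarity, $u$ is a solution in $B_2$ and
\[
0\in\supp u\subset\{x_d\le-c_0|x|^2\}
\]
for some $c_0>0$. Shrinking the neighborhood, we may also assume that $u\in H^1(B_2)$ and that $\gamma-1\in W^{s,p}(\R^d)$. By the density of smooth functions,
\begin{equation}\label{eq:modulus}
\sup_{|h|\le1/\tau}\norm{\gamma(\cdot+h)-\gamma}_p=o(\tau^{-s})\qquad\text{as }\tau\to\infty.
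\end{equation}

From now on we replace $u$ and $\gamma$ by $u(\cdot/\tau)$ and $\gamma(\cdot/\tau)$. Fix a radial mollifier $\chi_0\ge0$ supported in $B_1$, and put
\begin{gather*}
a=(\gamma*\chi_0)^{1/2},\qquad f=|\gamma-a^2|+|\nabla a|+|\nabla^2a|,\\
g(x)=\norm f_{L^2(B_1(x))},\qquad U(x)=\norm u_{H^1(B_1(x))}.
\end{gather*}
The function $g$ is bounded uniformly in $\tau$, and \eqref{eq:modulus} gives
\begin{equation}\label{eq:g}
\norm g_p^p=o(\tau^{d-sp})=o(\tau^{(d+2-p)/2}).
\end{equation}

The function $v=au$ solves $\Delta v=\dv F+F_0$, where
\[
F=a^{-1}(a^2-\gamma)\nabla u,\qquad F_0=a^{-1}\nabla a\cdot F+u\Delta a.
\]
Thus $\int_{B_1(x)}(|F|+|F_0|)\lesssim g(x)U(x)$, and the smooth function $V=v*\chi_0$ satisfies
\[
|\Delta V|\lesssim gU,\qquad|V|+|\nabla V|\lesssim U.
\]

Conversely, we can control $U$ by $V$. If $E$ is the fundamental solution of $\Delta$, then $N=E-E*\chi_0$ is supported in $\overline B_1$, we have $N,\nabla N\in L^1$, and $v-V=N*\Delta v$. The inequalities of Caccioppoli and De Giorgi give $U(x)\lesssim\norm u_{L^1(B_2(x))}$. Hence $U\lesssim1_{B_3}*(|V|+gU)$.

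Let $W=\chi(\cdot/\tau)V$, where $\chi\in C_c^\infty(B_1)$ equals one in $B_{1/2}$. Let $U_0=U1_{B_{\tau/3}}$ and $U_1=U1_{B_\tau\setminus B_{\tau/3}}$. We have shown that
\begin{equation}\label{eq:system}
|\Delta W|\lesssim gU_0+U_1,\qquad U_0\lesssim1_{B_3}*(|W|+gU_0+U_1).
\end{equation}

\subsection{End of the Proof}

Fix $\theta=\min\{\frac1{10},\frac{c_0}{36}\}$. On the support of $U_1$ we have $x_d\le C-c_0|x|^2/\tau$, so $\phi_k\le C-c_0\tau/18$ there. Also $U_1\lesssim\tau^{d/2}$. On the other hand $0\in\supp u$, so $\norm{e^{\phi_k}U_0}_2\ge c_\delta e^{-\delta\tau}$ for every $\delta>0$ and large $\tau$. Therefore, uniformly in $k$,
\begin{equation}\label{eq:cutoff}
\tau^{1/2}\norm{e^{\phi_k}U_1}_2=o(1)\norm{e^{\phi_k}U_0}_2.
\end{equation}

Split $g=g_0+g_1$, where $g_1$ is the restriction of $g$ to $\{g>\varepsilon\tau^{-1/2}\}$. Convolution with $1_{B_3}$ maps both $L^r$ and $L^2$ to $L^2\cap L^{r'}$, and $\phi$ is Lipschitz in $B_{2\tau}$. So \eqref{eq:system} and Lemma~\ref{lem:Carleman} imply
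\[
\norm{e^\phi U_0}_{r'}+\tau^{-1/4}\norm{e^\phi U_0}_2\lesssim\norm{e^\phi g_1U_0}_r+\tau^{1/4}\norm{e^\phi(g_0U_0+U_1)}_2.
\]
Fix $\varepsilon$ small. By \eqref{eq:cutoff}, the last term is absorbed when $\tau$ is large, and
\begin{equation}\label{eq:final}
0<\norm{e^{\phi_k}U_0}_{r'}\lesssim\norm{e^{\phi_k}g_1U_0}_r\qquad\text{for all }|k-e_d|\le\theta.
\end{equation}

Apply Theorem~\ref{thm:Wolff} to $d\mu=(e^{\theta|x|^2/\tau}g_1U_0)^r\,dx$ and the ball $\{rk\mid|k-e_d|\le\theta\}$. We get points $rk_j$ and disjoint sets $E_j$. By H\"older's inequality,
\[
\norm{e^{\phi_{k_j}}g_1U_0}_r\lesssim\norm{e^{\phi_{k_j}}g_1U_0}_{L^r(E_j)}\le|E_j|^{\frac1{d+2}}\norm{g_1}_{L^{d+2}(E_j)}\norm{e^{\phi_{k_j}}U_0}_{r'}.
\]
Together with \eqref{eq:final}, this says that $|E_j|^{-1}\lesssim\int_{E_j}g_1^{d+2}$. We sum in $j$ and use \eqref{eq:g}:
\[
1\lesssim\int g_1^{d+2}\le(\varepsilon\tau^{-1/2})^{d+2-p}\norm g_p^p=o(1).
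\]
This contradiction proves Theorem~\ref{thm:UC}.

\section{The Correction Theorem}\label{sec:correction}

Write $x=(t,y,z)\in\R\times\R\times\R^n$, with $n=d-2$, and let $H=\{t<0\}$. In the next theorem $\kappa(t)$ is a local frequency, $\rho$ is a local size and $\epsilon$ is a relative error. We write $B^x=B_{1/\kappa(t)}(x)$.

\begin{theorem}\label{thm:correction}
For every $A\ge1$ there are $\eta>0$ and $C$ with the following property. Let $\kappa,\rho>0$ and $u_0$ be smooth real functions in $H$, and let $\epsilon>0$ be locally Lipschitz. Suppose that:
\begin{enumerate}
\item[(i)] $|\kappa'|\le\eta\kappa^2$, and $\kappa\to\infty$ as $t\to0$.
\item[(ii)] $|\nabla^j\rho|+|\nabla^ju_0|\le A\kappa^j\rho$ for $0\le j\le4$, and $\sup_{B^x}|\nabla u_0|\ge A^{-1}(\kappa\rho)(x)$.
\item[(iii)] $|\Delta u_0|\le\epsilon\kappa^2\rho$, where $\epsilon\le\eta$ and $|\nabla\epsilon|\le\eta\kappa\epsilon$.
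\end{enumerate}
Then there are real $b,v\in C^1(H)$ such that $L_{1+b}(u_0+v)=0$ and
\[
|b|+\kappa^{-1}|\nabla b|\le C\epsilon,\qquad|v|+\kappa^{-1}|\nabla v|\le C\epsilon\rho.
\]
\end{theorem}

The linearized equation $\Delta v+\dv(b\nabla u_0)=e$ is underdetermined. We solve it by weighted least squares, an idea familiar from gluing constructions such as Corvino's \cite{Cor}. That is, we look for
\begin{equation}\label{eq:ansatz}
v=\rho^2\Delta\psi,\qquad b=-\nabla u_0\cdot\nabla\psi.
\end{equation}
The equation becomes $\mathcal T\psi=e$, where $\mathcal T$ is the elliptic operator of order four with quadratic form
\[
\mathcal Q(\psi)=\int_H\rho^2|\Delta\psi|^2+|\nabla u_0\cdot\nabla\psi|^2.
\]

For small $\eta$ we have $10B^x\subset H$, and each of $\kappa$, $\rho$ and $\epsilon$ is comparable to a constant in $10B^x$. We fix a cover of $H$ by balls $\frac12B^{x_i}$ such that the balls $4B^{x_i}$ have bounded overlap, and a subordinate partition of unity with derivatives $O(\kappa^j)$. Constants in this section depend only on $A$ and $d$.

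\subsection{Coercivity}

Let $\mathcal H$ be the completion of $C_c^\infty(H)$ in the norm
\[
\norm\psi_{\mathcal H}^2=\sum_{j=0}^2\int_H\rho^2\kappa^{4-2j}|\nabla^j\psi|^2.
\]

\begin{lemma}\label{lem:coercive}
If $\eta$ is small, then $\mathcal Q(\psi)\sim\norm\psi_{\mathcal H}^2$.
\end{lemma}
\begin{proof}
The upper bound follows from (ii). Interior estimates for the Laplacian, summed over the cover, give
\begin{equation}\label{eq:c1}
\norm\psi_{\mathcal H}^2\lesssim\mathcal Q(\psi)+\int\rho^2\kappa^4\psi^2.
\end{equation}

We claim that for every $\theta>0$ there is $C_\theta$ such that, if $\eta$ is small in terms of $\theta$, then for all $x$
\begin{equation}\label{eq:c2}
\int_{B^x}\rho^2\kappa^4\psi^2\le\theta\int_{B^x}\rho^2\kappa^2|\nabla\psi|^2+C_\theta\int_{B^x}\kappa^2|\nabla u_0|^2\psi^2.
\end{equation}
If not, we rescale to the unit ball along a sequence with $\eta\to0$. We get functions $\psi_i$ that are bounded in $H^1$ and have $L^2$ norm one, and rescalings $U_i$ of $u_0/\rho(x)$, such that $\norm{\psi_i\nabla U_i}_2\to0$. Along a subsequence, $\psi_i\to\psi$ in $L^2$ and $U_i\to U$ in $C^2$. The function $U$ is harmonic by (iii) and nonconstant by (ii), so $\nabla U\ne0$ almost everywhere. Since $\psi\nabla U=0$, we get $\psi=0$, which is impossible.

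Finally, we integrate by parts and use (i) and (iii):
\begin{align*}
\int\kappa^2|\nabla u_0|^2\psi^2&=-2\int\kappa^2u_0\psi\,\nabla u_0\cdot\nabla\psi-\int u_0\psi^2\dv(\kappa^2\nabla u_0)\\
&\lesssim\mathcal Q(\psi)^{1/2}\norm\psi_{\mathcal H}+\eta\norm\psi_{\mathcal H}^2.
\end{align*}
Sum \eqref{eq:c2} over the cover and insert it in \eqref{eq:c1}. The lemma follows if we choose first $\theta$ and then $\eta$ small.
\end{proof}

\subsection{End of the Proof}

Let $\mathrm d$ be the distance for the metric $\kappa^2dx^2$. If $e$ is supported in $B^{x_i}$, Lemma~\ref{lem:coercive} gives a solution $\psi\in\mathcal H$ of $\mathcal T\psi=e$. This solution decays exponentially, by Agmon's argument. Indeed, use the partition of unity to smooth the function $\min\{\mathrm d(\cdot,x_i),\mathrm d(x,x_i)\}$ into a function $D$ with $|\nabla^jD|\lesssim\kappa^j$ for $j=1,2$. Then
\[
\mathcal Q(\psi,e^{2\alpha D}\psi)\ge\mathcal Q(e^{\alpha D}\psi)-C\alpha\norm{e^{\alpha D}\psi}_{\mathcal H}^2\qquad\text{for }0<\alpha\le1.
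\]
For a small $\alpha$, which depends only on $A$ and $d$, we deduce that
\begin{equation}\label{eq:Agmon}
\norm{\rho\kappa^2\psi}_{L^2(2B^x)}\lesssim e^{-\alpha\,\mathrm d(x,x_i)}\norm{e/(\rho\kappa^2)}_2.
\end{equation}

Denote by $[h]_x$ the $L^{2d}$ average of $h$ over $B^x$, and set
\[
\norm e_*=\sup_{x\in H}\frac{[e]_x}{(\epsilon\rho\kappa^2)(x)}.
\]
Over a distance $R$, the functions $\epsilon$ and $\kappa$ change at most by a factor $e^{\eta R}$. Consequently there are $\lesssim(1+R)^de^{C\eta R}$ centers $x_i$ within distance $R$ of any point. If $\eta\ll\alpha$ and $\norm e_*<\infty$, we may split $e$ with the partition of unity and sum \eqref{eq:Agmon}. We obtain a solution $\psi$ that depends linearly on $e$. By the interior $W^{4,2d}$ estimate for $\mathcal T$, it satisfies
\[
\sum_{j\le4}\kappa^{-j}[\nabla^j\psi]_x\lesssim\norm e_*\,\frac{\epsilon}{\rho\kappa^2}(x).
\]

Define $v_e$ and $b_e$ by \eqref{eq:ansatz}. By Sobolev embedding they obey the bounds of the theorem, with constant $C\norm e_*$. Moreover $[\Delta v_e]_x\lesssim\norm e_*(\epsilon\rho\kappa^2)(x)$. The equation $L_{1+b_e}(u_0+v_e)=0$ reads
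\[
e=-\Delta u_0-\dv(b_e\nabla v_e).
\]
We have $\norm{\Delta u_0}_*\lesssim1$ and $\norm{\dv(b_e\nabla v_{e'})}_*\lesssim\eta\norm e_*\norm{e'}_*$. For small $\eta$, the contraction principle gives a solution with $\norm e_*\lesssim1$. This proves Theorem~\ref{thm:correction}.

\section{The Counterexample}\label{sec:counter}

As in the examples of Pli\'s \cite{Plis} and Meshkov \cite{Mes}, the rate of decay of $u_0$ increases through a sequence of thin slabs. Wolff \cite{W2} had already exploited concentration on thin sets, in a counterexample to strong unique continuation with gradient potentials.

In each slab we use two kinds of waves. The \emph{ridge waves} live in Knapp plates, aligned along a lattice of two-dimensional planes, and they are responsible for the main error. The \emph{carrier waves} are almost harmonic and fill the space between the planes. Each wave is cut off only where another one is much larger.

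\subsection{The Waves}

Fix a large integer $m_0$. For $m\ge m_0$ we put
\[
\tau=\tau_m=2^m,\qquad K=m^2,\qquad t_m=-\sum_{i\ge m}i^{-2},\qquad I_m=[t_m,t_{m+1}],
\]
and we let $I_m^*$ be the $\frac1{10K}$-neighborhood of $I_m$. We omit the index $m$ when possible. Let $\varphi=\varphi_m$ be the quadratic polynomial determined by
\[
\varphi_m'(t)=\tau+M(t-t_m),\qquad M=3K\tau,\qquad\varphi_m(t_m)=\varphi_{m-1}(t_m),
\]
where we start from $\varphi_{m_0-1}(t)=2\tau_{m_0}(t-t_{m_0})$. In $I_m^*$, the ratio $\vartheta=\varphi'/\tau$ lies in $[0.7,4.3]$. The slope reaches $4\tau$ at the end of $I_m$, and the next stage begins with slope $2\tau$. Hence, where two consecutive stages overlap,
\begin{equation}\label{eq:gap}
\varphi_{m-1}'-\varphi_m'\ge\tau_m/2.
\end{equation}

The transversal scales are
\[
h=\tau^{-3/4},\qquad R=\frac1{Mh}=\frac{\tau^{-1/4}}{3K},\qquad\mathcal L_m=\frac R{4\sqrt n}\,\mathbb Z^n.
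\]
Every $z\in\R^n$ is within $R/8$ of the lattice $\mathcal L_m$. For $c\in\mathcal L_m$ we write
\[
r=|z-c|,\qquad e_r=\frac{z-c}r,\qquad Z=\frac{z-c}h,\qquad T=\tau^{1/2}(t-t_m).
\]

A \emph{wave} is a function $e^S$ together with two closed sets, its \emph{zone} and a smaller \emph{core}. For a wave of stage $m$, we require $t\in I_m^*$ in the zone and $\dist(t,I_m)\le\frac1{20K}$ in the core, besides the conditions below. We call $E=e^{-S}\Delta e^S$ the error of the wave.

\medskip\noindent\textbf{Carrier waves.} For $c\in\mathcal L_m$, let
\[
S_c=-\varphi\big(t+i(r-R)\big)-\tfrac12MR^2-\tfrac{n-1}2\log(r/h).
\]
The zone is $h/2\le r\le R/2$, and the core is $h\le r\le R/4$. Since $e^{S_c}$ is $r^{-(n-1)/2}$ times a holomorphic function of $t+ir$, the error is
\begin{equation}\label{eq:Ec}
E_c=-\frac{(n-1)(n-3)}{4r^2}.
\end{equation}
In the zone we have
\begin{equation}\label{eq:modc}
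\re S_c=-\varphi(t)-\frac rh+\frac{Mr^2}2-\frac{n-1}2\log\frac rh,\qquad\partial_r\re S_c\le-\frac1{2h}.
\end{equation}

\medskip\noindent\textbf{Ridge waves.} For $c\in\mathcal L_m$ and $j\in\mathbb Z$, let $\omega_j$ be the value of $\varphi'$ at $T=j$, and let
\[
S_{c,j}=-\varphi(t)+K-K(T-j)^2-|Z|^2+i\omega_jy+i\nu_j(T)Z_1.
\]
The zone is $|T-j|\le1$, $|Z|\le2K$, and the core is $|T-j|\le\frac34$, $|Z|\le K$. We keep only those $j$ for which the zone is not empty. The real smooth function $\nu_j$ vanishes for $T\le j$, it is $O(K^{1/2})$ together with each derivative, and it satisfies
\begin{equation}\label{eq:nu}
\nu_j=(10K\vartheta)^{1/2}\quad\text{and}\quad\vartheta\dot\nu_j+2\nu_j=0\qquad\text{at }T=j+\tfrac12,
\end{equation}
where the dot denotes $d/dT$.

To compute the error, note that $\varphi'^2-\omega_j^2=6K\tau^{3/2}\vartheta\,(T-j)+O(K^2\tau)$. Expanding $\Delta S+\nabla S\cdot\nabla S$, we find in the zone
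\begin{multline*}
E_{c,j}=\tau^{3/2}\Big[10K\vartheta\,(T-j)-\nu_j^2-2iZ_1(\vartheta\dot\nu_j+2\nu_j)\\
+4|Z|^2-2n\Big]+O(K^3\tau).
\end{multline*}
By \eqref{eq:nu}, the brackets for $j$ and $j+1$ agree at $T=j+\frac12$. Therefore
\begin{equation}\label{eq:Ej}
|E_{c,j}|\lesssim K^2\tau^{3/2},\qquad|E_{c,j}-E_{c,j+1}|\lesssim K^2\tau^{3/2}\big|T-j-\tfrac12\big|+K^3\tau,
\end{equation}
the second bound holding in the common zone. Two consecutive ridge waves can cancel each other on the plane $T=j+\frac12$, and \eqref{eq:nu} makes their errors cancel as well. This is where we need $d\ge3$.

\medskip
Stage $m_0-1$ consists of one harmonic wave, with $S=-\varphi_{m_0-1}(t)+2i\tau_{m_0}y$. Its zone is $t\le t_{m_0}+\frac1{10m_0^2}$ and its core is $t\le t_{m_0}+\frac1{20m_0^2}$.

For each wave, choose a smooth cutoff $\chi$ that is supported in the zone, equals one in the core, and satisfies $|\nabla^l\chi|\lesssim_l\tau^l$. We define
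\[
u_0=\re\sum_{\text{waves}}\chi e^S\qquad\text{in }H.
\]
The zones have bounded overlap. In each zone,
\begin{equation}\label{eq:grad}
\nabla S=\begin{cases}-\varphi'\,(e_t+ie_r)+o(\tau)&\text{for carriers},\\-\varphi'\,(e_t-ie_y)+o(\tau)&\text{for the other waves},\end{cases}
\end{equation}
and $\nabla^lS=o(\tau^l)$ for $l\ge2$. Here and below, $o(\cdot)$ refers to $m\to\infty$.

\subsection{Dominant Waves}

Let $\mm(x)$ be the largest modulus at $x$ among the waves whose zone contains $x$.

\begin{lemma}\label{lem:dominant}
If $x$ lies in the zone of a wave, but not in the interior of its core, then $|e^{S(x)}|\lesssim e^{-K/2}\mm(x)$.
\end{lemma}
\begin{proof}
There are five cases. In the first four we compare with a wave of the same stage, and we omit the common factor $e^{-\varphi(t)}$.
\begin{itemize}
\item A ridge wave with $|T-j|\ge\frac34$ is at most $e^{-K/2}$ times the neighboring ridge wave with $|T-j'|\le\frac14$.
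\item A ridge wave with $|Z|\ge K$ has modulus at most $e^{K-K^2}$, while the carrier of the same $c$ has modulus at least $e^{-3K}$.
\item A carrier with $r\le h$ has modulus $O(1)$, while some ridge wave has modulus at least $e^{3K/4-1}$.
\item Consider a carrier with $r\ge R/4$. The nearest lattice point is at distance $r'\le R/8$. If $r'\ge h$ we compare with its carrier, and otherwise with one of its ridge waves. By \eqref{eq:modc}, the ratio is at most $e^{-R/(16h)}$, and $R/h=\tau^{1/2}/(3K)$.
\item Suppose that $\dist(t,I_m)\ge\frac1{20K}$. At any point, the largest wave of stage $m$ has modulus between $e^{-\varphi_m-\tau^{1/2}}$ and $e^{-\varphi_m+K}$. By \eqref{eq:gap}, the adjacent stage that contains $t$ satisfies $\varphi_{m\pm1}\le\varphi_m-c\tau/K$, so it dominates. The cutoff of the initial wave is treated in the same way.\qedhere
\end{itemize}
\end{proof}

In particular, the maximum that defines $\mm$ is always attained inside a core. Hence $\log\mm$ is locally Lipschitz, with constant $O(\tau)$.

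Choose a smooth function $\kappa(t)$ that equals $\tau_{m_0}$ for $t\le t_{m_0}$, and satisfies $\kappa\sim\tau_m$ and $|\kappa'|\lesssim m^2\kappa$ in $I_m$. Let $\beta_m(t)$ be a cutoff that equals one in $I_m^*$, is supported in $[t_{m-1},t_{m+2}]$, and has derivative $O(m^2)$. Our bound for the relative error will be
\begin{equation}\label{eq:eps}
\epsilon_0(x)=\frac1{\kappa(t)}+\sum_{m\ge m_0}\beta_m(t)\,m^{10}\tau_m^{-1/2}\Big(1+\frac{\dist(z,\mathcal L_m)}{h_m}\Big)^{-2}.
\end{equation}
Since $\kappa\epsilon_0\ge1$, the quantities $\epsilon_0$, $|\nabla\epsilon_0|/(\kappa\epsilon_0)$ and $|\kappa'|/\kappa^2$ tend to zero uniformly as $m_0\to\infty$.

\subsection{Interference}

Waves of similar size may nearly cancel. The next lemma shows that $u_0$ nevertheless remains non-degenerate, and that its error is small compared with its true size.

\begin{lemma}\label{lem:interference}
Take any sequence of pairs $(m_0,x)$ with $x\in H$ and $m_0\to\infty$. Along a subsequence there are numbers $\lambda>0$ such that the functions
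\[
X\mapsto\lambda^{-1}u_0\big(x+X/\kappa(x)\big)
\]
converge in $C^\infty_{\rm loc}(\R^d)$ to a nonconstant real analytic function, and
\[
|\Delta u_0(x)|\lesssim\lambda\,(\epsilon_0\kappa^2)(x).
\]
\end{lemma}
\begin{proof}
Write $\kappa=\kappa(x)$. All the stages that matter near $x$ have $\tau\sim\kappa$. We call a wave \emph{active} if its zone contains $x$ and its modulus there is at least $\kappa^{-3}\mm(x)$.

The factor $e^{-K/2}$ is smaller than any power of $\tau$. So, by Lemma~\ref{lem:dominant}, the cutoffs of the active waves equal one for $X$ in any fixed compact set. On such a set, the other waves and their $X$-derivatives are $O(\kappa^{-3}\mm(x))$.

\emph{Groups.} Passing to a subsequence, we assume that the number of active waves is constant and that $\zeta=\lim\nabla S(x)/\kappa$ exists for each of them. By \eqref{eq:grad}, the real and imaginary parts of $\zeta$ are nonzero. We put two waves in the same group if their limits are equal or conjugate. Since only real parts enter $u_0$, we may conjugate a wave and assume that the limits in a group are equal.

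Waves of different stages lie in different groups, by \eqref{eq:gap}. A ridge wave and a carrier also do, because $e_y\perp e_r$. At most two ridge waves of one stage are active, and they are consecutive.

Now let two carriers of one stage be active, with centers $c\ne c'$. By \eqref{eq:modc}, we have $|r-r'|\lesssim h\log\tau=o(R)$. Since $|c-c'|\gtrsim R$, it follows that $r\sim r'\sim R$ and $|e_r-e_{r'}|\gtrsim1$. They can therefore share a group only if $e_r+e_{r'}\to0$. We conclude that every group is a single wave, a pair of ridge waves, or a pair of carriers.

\emph{Pairs.} For a pair $w,w'=we^\sigma$, put $\delta=\nabla\sigma(x)/\kappa$. Then $\delta\to0$. We claim that
\begin{equation}\label{eq:pair}
|\delta|\gtrsim\tau^{-1/4},\qquad\kappa^{-l}|\nabla^l\sigma|\lesssim_l\tau^{-1/2}\quad\text{for }l\ge2,
\end{equation}
the second bound being locally uniform in $X$.

For a ridge pair we have $|w'/w|=e^{2K(T-j-1/2)}$. Both waves are active, so $T-j-\frac12\to0$, and $|\partial_{z_1}\sigma|=|\nu_j|/h\gtrsim\tau^{3/4}$. For a carrier pair we have $\sigma=\overline{S_{c'}}-S_c$, and $|\partial_t\sigma|=M(2R-r-r')\ge\tau^{3/4}$. In both cases, direct differentiation gives $\kappa^{-l}|\nabla^l\sigma|\lesssim K^C\tau^{-3/4}$ for $l\ge2$. This proves \eqref{eq:pair}.

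We define the size of a single wave as $\lambda_G=|w(x)|$, and the size of a pair as
\begin{equation}\label{eq:size}
\lambda_G=|w(x)+w'(x)|+|\delta||w'(x)|\gtrsim\tau^{-1/4}\max\{|w(x)|,|w'(x)|\}.
\end{equation}
By \eqref{eq:pair}, the sum of a pair at the point $x+X/\kappa$ equals
\[
\big(e^{\zeta\cdot X}+o(1)\big)\Big[w(x)+w'(x)+w'(x)\big(\delta\cdot X+o(|\delta|)\big)\Big],
\]
with errors in $C^\infty_{\rm loc}$. Thus, along a subsequence, each group divided by its size converges to $e^{\zeta\cdot X}P(X)$, where $P\ne0$ is a polynomial of degree at most one.

\emph{The limit.} Let $\lambda=\max_G\lambda_G$. By \eqref{eq:size} we have $\lambda\gtrsim\kappa^{-1/4}\mm(x)$, so the inactive waves disappear in the limit. Along a subsequence, the limit is $\re\sum_Gc_Ge^{\zeta_G\cdot X}P_G(X)$ with $\max_Gc_G=1$. The vectors $\zeta_G$ and $\overline{\zeta_G}$ are all distinct and nonzero. By the linear independence of exponential polynomials, the limit is not constant.

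\emph{The error.} We estimate the contributions to $|\Delta u_0(x)|$.
\begin{itemize}
\item The inactive waves contribute $O(\kappa^{-1}\mm)=O(\kappa\lambda)$.
\item A single carrier contributes $O(r^{-2}\lambda)$ by \eqref{eq:Ec}, where $r\ge\max\{h,\dist(z,\mathcal L_m)\}$.
\item A carrier pair contributes $O(R^{-2}\tau^{1/4}\lambda)=O(\kappa\lambda)$, by \eqref{eq:Ec} and \eqref{eq:size}.
\item A single ridge wave contributes $O(K^2\tau^{3/2}\lambda)$ by \eqref{eq:Ej}.
\end{itemize}
For a ridge pair we write $\Delta(w+w')=E'(w+w')+(E-E')w$. The formula for $|w'/w|$ shows that $|T-j-\frac12|\,|w|\lesssim|w+w'|$. Then \eqref{eq:Ej} and \eqref{eq:size} give $O(K^2\tau^{3/2}\lambda)$ again.

Ridge waves occur only where $\dist(z,\mathcal L_m)\le2Kh$. Comparing with \eqref{eq:eps}, we see that every contribution is $O(\epsilon_0\kappa^2\lambda)$.
\end{proof}

\subsection{End of the Proof}

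Let $\rho_0(x)=\sup_{B^x}|u_0|$. In Lemma~\ref{lem:interference}, the ratio $\rho_0(x)/\lambda$ tends to a positive finite limit. Arguing by contradiction, we find a constant $A_0$ such that, for all large $m_0$ and all $x\in H$, we have $\rho_0(x)>0$ and
\begin{gather*}
\sup_{4B^x}|\nabla^ju_0|\le A_0(\kappa^j\rho_0)(x)\quad\text{for }j\le4,\qquad\sup_{B^x}|\nabla u_0|\ge A_0^{-1}(\kappa\rho_0)(x),\\
|\Delta u_0|\le A_0\epsilon_0\kappa^2\rho_0.
\end{gather*}
The case $j=0$ shows that $\rho_0$ is comparable to a constant in each $B^x$. With a partition of unity we obtain a smooth $\rho\sim\rho_0$ such that $|\nabla^j\rho|\lesssim\kappa^j\rho$.

Hypothesis (ii) of Theorem~\ref{thm:correction} now holds with $A$ independent of $m_0$. Hypotheses (i) and (iii) hold with $\epsilon=C\epsilon_0$ once $m_0$ is large. We fix such an $m_0$, apply the theorem, and define
\[
(\gamma,u)=(1+b,\,u_0+v)\quad\text{for }t<0,\qquad(\gamma,u)=(1,0)\quad\text{for }t\ge0.
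\]

Since $|b|\lesssim\epsilon_0$, and $\epsilon_0\to0$ uniformly as $t\to0$, the function $\gamma$ is continuous and lies between $\frac12$ and $2$. For $t\in I_m$ and $m>m_0$ we have
\[
\rho\lesssim\mm\le e^{-\varphi_m(t)+2K}\qquad\text{and}\qquad\varphi_m(t)\ge2^{m-1}/m^2.
\]
Hence $u$ and $\nabla u$ tend to zero uniformly as $t\to0$. Thus $u\in C^1(\R^d)$, and $L_\gamma u=0$ across the hyperplane. Because $|v|\ll\rho_0$, the function $u$ does not vanish identically in any ball $B^x$. Therefore $\supp u$ contains $\{t=0\}$.

It remains to measure the regularity of $b$ near $t=0$; elsewhere it is $C^1$. With a partition of unity in $t$, write $b=\sum b_m$ near $t=0$, where $b_m$ is supported in $\{t\in I_m^*\}$ and $|b_m|+\tau_m^{-1}|\nabla b_m|\lesssim\epsilon_0$.

For $p<\infty$, the mean of $(1+\dist(z,\mathcal L_m)/h)^{-2p}$ over a period is
\[
\lesssim m\big((h/R)^n+(h/R)^{2p}\big),\qquad\text{where }h/R=3K\tau^{-1/2}.
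\]
So \eqref{eq:eps} implies, on every fixed ball and for all $1\le p\le\infty$,
\[
\norm{b_m}_p+\tau_m^{-1}\norm{\nabla b_m}_p\lesssim m^C\Big(\tau_m^{-1}+\tau_m^{-\frac12-\frac{d-2}{2p}}\Big).
\]
By interpolation, for $0<s<1$ we get
\[
\norm{b_m}_{W^{s,p}}\lesssim m^C\,2^{m(s-\min\{1,s_d(p)\})}.
\]
This is summable if $s<\min\{1,s_d(p)\}$, and the proof of Theorem~\ref{thm:counter} is complete.

\subsection*{Notations}

\begin{itemize}
\item Relations: $A\lesssim B$ means $A\le CB$, and $A\sim B$ means $A\lesssim B\lesssim A$. We write $A\ll B$ if $A\le cB$ for a sufficiently small $c$. The constants do not depend on $\tau$, $m$ or $m_0$, except in the final Sobolev estimate, where $m_0$ is fixed.
\item Sets: $B_R(x)$ is the ball of radius $R$ and center $x$, and $B_R=B_R(0)$. The ball $AB$ has the same center as $B$ and $A$ times its radius. $|E|$ is the Lebesgue measure of $E$, and $1_E$ is its indicator function.
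\item Vectors: $e_t$ and $e_y$ are the coordinate vectors of $t$ and $y$. The dot product of complex vectors is bilinear.
\item Spaces: $W^{s,p}$ is the Sobolev--Slobodeckij space, with $W^{s,\infty}=C^{0,s}$ for $0<s<1$. $L^{r,2}$ is a Lorentz space, and $\norm\cdot_p$ is the norm of $L^p$.
\item $|\Phi'|$ is the conformal factor of a M\"obius map $\Phi$.
\end{itemize}

\end{document}
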